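# Reductions of crystalline representations in all regular weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K/\mathbf Q_p$ be unramified, with $p$ odd. For every regular Hodge–Tate weight, however large, we express the special fibre of the crystalline locus of the Emerton–Gee stack, as a cycle, in terms of data in characteristic $p$. This gives a criterion for an arbitrary $n$-dimensional mod $p$ representation, tame or wild, to have a crystalline lift of that weight. When only finitely many Wach lattices are involved, the criterion becomes an admissibility condition on the action of $\Gamma$ on one of them.

## 1. Introduction

Serre's recipe [Ser] reads the weight of a modular mod $p$ representation from its restriction to a decomposition group at $p$. Its generalizations to dimension $n$ [Her, GHS] are explicit only when that restriction is tame. For tame and generic representations, weight elimination was proved in [LLL], and modularity of the predicted weights in [LLLM]. Behind these results lies a local question: given $\bar\rho:G_K\to\mathrm{GL}_n(\overline{\mathbf F}_p)$ and a weight $\lambda$, does $\bar\rho$ have a crystalline lift of weight $\lambda$?

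Much is known for weights in $[0,p]$ [GLS, Bar1] and in dimension two (see [EGPZ]). Serre weights, however, require the range $[0,(n-1)p]$. For arbitrary weights, Bhatt, Gee and Kisin [BGK] give a necessary condition on $\bar\rho^{\rm ss}$, which they note is not sufficient in general. We give a necessary and sufficient condition on $\bar\rho$ itself, for all regular $\lambda$.

Let $p$ be odd and let $K/\mathbf Q_p$ be unramified of degree $f$. After twisting, we may assume that $\lambda=(\lambda_j)_{j\in\mathbf Z/f}$ is *effective*, meaning that its entries are nonnegative. Let $\mathcal X$ be the Emerton–Gee stack, and let $Z^\lambda$ be the cycle of the special fibre of its crystalline locus of weight $\lambda$.

The $(\varphi,\Gamma)$-module of $\bar\rho$ is defined over a Laurent series ring in a variable $v$. A *Wach lattice* in it is a $\varphi$-stable lattice $M$ on which $\Gamma$ acts trivially modulo $v$. If we forget Frobenius, what remains is a pair of $\Gamma$-stable lattices $\varphi^*M\subset M$. Such pairs in relative position $\mu$ form a smooth variety over $\mathbf F_p$, with closure $\Lambda_\mu$. From $\Lambda_\mu$ we construct two objects in characteristic $p$:

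- for $f=1$, a symmetric polynomial $\chi_\mu$, which records the equivariant multiplicities of $\Lambda_\mu$ (Definition 3.3);
- for any $f$, a cycle $W_\mu$ on $\mathcal X_{\rm red}$, which is the virtual count of Wach lattices whose pair lies in $\Lambda_\mu$ (Definition 4.1).

Write $\eta=(n-1,\dots,1,0)$, and write $s_\nu$ for the Schur polynomial.

**Theorem 1.1.** *The $\chi_\mu$, for $\mu\in\mathbf Z^n$ regular and effective, form a basis of $\mathbf Z[X_1,\dots,X_n]^{S_n}$. For a regular effective weight $\lambda$, expand*
$$s_{\lambda_j-\eta}=\sum_{\mu_j}a(\lambda_j,\mu_j)\,\chi_{\mu_j},\qquad\text{and put}\quad a(\lambda,\mu)=\prod_j a(\lambda_j,\mu_j).$$
*Then $a(\lambda,\mu)\ge0$, and*
$$Z^\lambda=\sum_\mu a(\lambda,\mu)\,W_\mu .$$
*In particular, let $e_{\bar\rho}$ denote multiplicity at $\bar\rho$. Then $\sum_\mu a(\lambda,\mu)\,e_{\bar\rho}(W_\mu)$ is the Hilbert–Samuel multiplicity of the crystalline deformation ring modulo $p$, and $\bar\rho$ has a crystalline lift of weight $\lambda$ if and only if this integer is nonzero.*

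**Remark 1.2.**

1. There is no bound on $\lambda$, no hypothesis on $\bar\rho$, and no relation between $p$ and $n$.
2. The theorem supplies a candidate for every Breuil–Mézard cycle, and this candidate is the only possible one (Corollary 4.3).
3. We do not prove the Breuil–Mézard conjecture or the modularity of any weight. In general the criterion involves intersection numbers, for which we have no closed combinatorial form. We do not assert that the $W_\mu$ are effective.

The intersection numbers can often be dispensed with. Call a Wach lattice *$\lambda$-admissible* if its pair lies in some $\Lambda_\mu$ with $a(\lambda,\mu)\neq0$. Every Wach lattice in relative position exactly $\lambda$ is $\lambda$-admissible. The $\lambda$-admissible lattices of $\bar\rho$ are the points of a projective scheme.

**Theorem 1.3.** *Let $\lambda$ be regular and effective, with largest entry $h$. If $\bar\rho$ has a crystalline lift of weight $\lambda$, then it has a $\lambda$-admissible Wach lattice. Conversely, every isolated $\lambda$-admissible lattice comes from such a lift.*

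*All $\lambda$-admissible lattices are isolated, so that a lift exists if and only if there is one, in each of the following cases:*

1. *$\bar\rho$ has no Wach lattice of degree less than the sum of the entries of $\lambda$;*
2. *$\lambda_{j,a}-\lambda_{j,b}\not\equiv m \pmod p$ for all $j,a,b$ and all integers $1\le m\le h/(p-1)$.*

This is a crystalline counterpart, valid for wildly ramified $\bar\rho$, of the admissibility criterion for tame types in [LLL]. Case (1) requires no genericity. After a twist, case (2) includes every Serre weight that is $(n-1)$-deep in its alcove.

The proof separates $\Gamma$ from Frobenius. We present the stack of Wach modules, integrally and in every weight, as the zero locus of a section of a vector bundle over a space of pairs of $\Gamma$-stable lattices. The section is transverse in characteristic zero. Modulo $p$ we need no transversality, because refined intersection commutes with specialization. The specialization of the space of pairs is then computed by torus localization, where the Weyl character formula appears.

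Several ingredients come from earlier work. Projective moduli of lattices over deformation rings are due to Kisin [Kis], and the truncation of Frobenius to Pappas and Rapoport [PR]. Degenerations of flag varieties were related to crystalline cycles in small weight by Bartlett [Bar2]; see also [BLL]. Feng and Le Hung [FLH] determine cycles for generic tame types by torus localization in the local models of [LLLM], and §3.2 follows their idea.

Section 2 recalls Wach modules and the Emerton–Gee stack. Section 3 constructs the space of pairs, the polynomials $\chi_\mu$ and the presentation. The theorems are proved in Section 4.

### 1.1. Notation and conventions

Let $\mathbf F$ be a finite field containing the residue field of $K$, enlarged whenever necessary, and let $\mathcal O=W(\mathbf F)$. Put $N=fn(n-1)/2$.

A *weight* is an $f$-tuple of weakly decreasing elements of $\mathbf Z^n$. It is *regular* if each of them is strictly decreasing. We write $\le$ for the dominance order. The cyclotomic character has weight $1$, and the $(\varphi,\Gamma)$-module of a representation means Fontaine's module of its dual.

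We use the intersection theory of [Ful], in the equivariant form of [EdG1].

## 2. Background

### 2.1. Wach modules

Let $\varphi$ and $\mathrm{Gal}(K(\mu_{p^\infty})/K)=\mathbf F_p^\times\times\Gamma$ act on $\mathbf Z_p[[\pi]]$ in the usual way, and fix a topological generator $\gamma$ of $\Gamma$. The ring of $\mathbf F_p^\times$-invariants is $S=\mathbf Z_p[[v]]$, where
$$v=\sum_{a\in\mathbf F_p}(1+\pi)^{[a]}-p$$
is a unit multiple of $\pi^{p-1}$. The element $E=v+p$ is a unit multiple of $\varphi(\pi)/\pi$. We have
$$\varphi(v)\in vE^{p-1}S^\times,\qquad \gamma(v)=v+c\,vE\quad\text{with } c\in S^\times. \tag{2.1}$$
For the second formula, note that $\gamma(v)-v$ vanishes at $v=0$ and at $E=0$, and that its derivative at $v=0$ has valuation one. It follows that $\gamma(E)/E=1+cv$.

For a $p$-adically complete $\mathcal O$-algebra $A$, put $S_A=(\mathcal O_K\otimes_{\mathbf Z_p}A)[[v]]=\prod_jA[[v]]$.

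**Definition 2.1.** A *Wach module* of height $\le h$ over $A$ is a projective $S_A$-module $M$ of rank $n$ with commuting semilinear operators $\varphi$ and $\gamma$, such that

- $\varphi^*M\to M$ is injective, with image $L\supset E^hM$;
- $(\gamma-1)M\subset vM$.

The $A$-module $M/L$ is then projective [PR]. Its rank is the *degree* of $M$. The operator $\gamma-1$ is topologically nilpotent by (2.1), so $\gamma$ defines a continuous action of $\Gamma$.

By Galois descent, étale $(\varphi,\Gamma)$-modules may be taken over the $p$-adic completion of $S_A[1/v]$. Thus a Wach module determines an étale $(\varphi,\Gamma)$-module $D$, and we call it a *Wach lattice* in $D$.

**Theorem 2.2** (Wach [Wa], Berger [Ber]).

1. *The representation attached to a Wach module $M$ over a finite flat $\mathcal O$-algebra is crystalline, and it determines $M[1/p]$.*
2. *Every crystalline representation over the ring of integers of a finite extension of $\mathcal O[1/p]$, of effective weight $\lambda$ with entries at most $h$, comes from a Wach module of height $\le h$. The $j$-th factor of $(M/L)[1/p]$ has elementary divisors $E^{\lambda_{j,1}},\dots,E^{\lambda_{j,n}}$.*

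We number the factors of $S_A$ so that (2) holds with no shift in $j$.

### 2.2. Deformation rings and the Emerton–Gee stack

We use the following results. Here $\lambda$ is regular, and $R$ is the framed deformation ring of $\bar\rho:G_K\to\mathrm{GL}_n(\mathbf F)$.

**(A)** There is a reduced $\mathcal O$-flat quotient $R^\lambda$ of $R$ whose points in finite $\mathcal O[1/p]$-algebras are the crystalline lifts of weight $\lambda$. If it is nonzero, then $R^\lambda[1/p]$ is regular of pure dimension $n^2+N$ [Kis].

**(B)** The stack $\mathcal X_{\rm red}$ is of finite type over $\mathbf F$ and has dimension $N$. The ring $R$ is versal for $\mathcal X$ at $\bar\rho$, and $Z^\lambda$ is the $N$-dimensional cycle on $\mathcal X_{\rm red}$ that pulls back to $[\operatorname{Spec}R^\lambda/p]$ for every $\bar\rho$ [EG1, §§1.2, 4.8, 8.3].

**(C)** The $\varphi$-stable lattices of height $\le h$ in a family of étale $\varphi$-modules form a projective scheme over the base, closed in the affine Grassmannian [PR], [EG2, §5].

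The condition $(\gamma-1)M\subset vM$ is closed. Hence the map $\mathrm{pr}$ from the stack of Wach modules of height $\le h$ to $\mathcal X$ is representable and projective.

## 3. Local results

Fix integers $s>h\ge0$, and put $J=(vE)^s$. All weights in this section have entries in $[0,h]$. Since $S/J=\mathbf Z_p[v]/J$, the automorphism $\gamma$ acts on $A[v]/J$ for every $\mathcal O$-algebra $A$.

### 3.1. Pairs of $\Gamma$-stable lattices

First take $f=1$, and put $L=A[v]^n$. Define schemes over $\mathcal O$ as follows:

- $\mathcal G(A)=\mathrm{GL}_n(A[v]/J)$;
- $\mathfrak b(A)=vE\cdot M_n(A[v]/J)$, and $\mathcal B=1+\mathfrak b$;
- $\mathrm{Gr}(A)$ is the set of $A[v]$-modules $L\subset M\subset E^{-h}L$ such that $E^{-h}L/M$ is projective over $A$.

An element $g\in\mathcal B(A)$ defines a semilinear operator $\gamma_g=g\circ\gamma$ on $L/JL$ and on $E^{-h}L/E^{-h}JL$. Let
$$\mathcal H=\{(g,M)\in\mathcal B\times\mathrm{Gr}\ :\ (\gamma_g-1)M\subset vM\}.$$
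This is a closed subscheme, and $\mathcal G$ acts on it by change of basis of $L$. Enlarging $s$ replaces it by an affine bundle.

For $\nu\in\mathbf Z^n$, put $M_\nu=\bigoplus_iE^{-\nu_i}A[v]$. For dominant $\mu$, let $\mathrm{Gr}_\mu$ be the $\mathcal G$-orbit of $M_\mu$, and let $\mathcal H_\mu$ be its preimage in $\mathcal H$. The $\mathcal H_\mu$ stratify $\mathcal H$.

**Lemma 3.1.**

1. *$\mathcal H_\mu$ is smooth over $\mathcal O$. Its fibres are geometrically irreducible of dimension $\dim\mathcal B+\#\{(a,b):\mu_b>\mu_a\}$.*
2. *On $\mathcal H_\mu$, the operator $\gamma_g$ on $M/EM$ has eigenvalues $\epsilon^{-\mu_1},\dots,\epsilon^{-\mu_n}$, where $\epsilon=1-p\,c(-p)$. Consequently $\mathcal H_\mu[1/p]$ is closed in $\mathcal H[1/p]$.*

Here and below, $\dim\mathcal B$ and $\dim\mathcal G$ are relative dimensions over $\mathcal O$.

*Proof.* In the standard basis of $M_\mu$, the $(a,b)$ entry of $\gamma_g$ is
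$$g_{ab}\,E^{\mu_a-\mu_b}(1+cv)^{-\mu_b}. \tag{3.1}$$
So $(g,M_\mu)$ lies in $\mathcal H$ exactly when $vE^{\mu_b-\mu_a}$ divides $g_{ab}$ for every pair with $\mu_b>\mu_a$. Each such pair imposes $\mu_b-\mu_a-1$ independent linear conditions on $g$, and it contributes $\mu_b-\mu_a$ to the dimension of $\mathrm{Gr}_\mu$. Thus $\mathcal H_\mu$ is an affine bundle over $\mathrm{Gr}_\mu$ of the stated dimension.

If $a\ne b$ and $\mu_a\ge\mu_b$, then (3.1) is divisible by $E$. The matrix is therefore triangular modulo $E$, with the stated diagonal. As $\epsilon$ is not a root of unity, in characteristic zero the characteristic polynomial determines $\mu$. $\square$

For regular $\lambda$, let $\mathbf M(\lambda)$ be the scheme-theoretic closure of $\mathcal H_\lambda[1/p]$ in $\mathcal H$. Let $\Lambda_\lambda$ be the reduced closure of $\mathcal H_{\lambda,\mathbf F}$.

The special fibre of $\mathbf M(\lambda)$ has pure dimension $\dim\mathcal B+N$, and it lies in the union of the $\mathcal H_\mu$ with $\mu\le\lambda$. By Lemma 3.1, the strata of this dimension are those with $\mu$ regular, and the others are smaller. Hence
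$$[\mathbf M(\lambda)_{\mathbf F}]=\sum_{\mu\le\lambda\text{ regular}}a(\lambda,\mu)\,[\Lambda_\mu] \tag{3.2}$$
for integers $a(\lambda,\mu)\ge0$ with $a(\lambda,\lambda)=1$. We take (3.2) as the definition of $a(\lambda,\mu)$. Proposition 3.4 shows that it agrees with the definition in Theorem 1.1.

**Lemma 3.2.** *At every point of $\mathbf M(\lambda)_{\mathbf F}$, the linear operator $\Theta=(\gamma_g-1)/(c(0)v)$ on $M/vM$ has eigenvalues $-\lambda_1,\dots,-\lambda_n$.*

*Proof.* By (2.1), $(\gamma_g-1)/v$ induces a linear operator on the vector bundle $M/EM$ over $\mathbf M(\lambda)$. On the generic fibre, its characteristic polynomial has roots $(1-\epsilon^{-\lambda_i})/p$. By flatness this holds on all of $\mathbf M(\lambda)$. These roots are congruent to $-c(0)\lambda_i$ modulo $p$. $\square$

### 3.2. A basis of symmetric polynomials

We keep $f=1$. Let $T\subset\mathcal G$ be the torus of constant diagonal matrices, with characters $x_1,\dots,x_n$. In either fibre of $\mathcal H$, the reduced $T$-fixed locus is the disjoint union of the affine spaces
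$$P_\nu=\mathcal B^T\times\{M_\nu\},\qquad \nu\in\{0,\dots,h\}^n .$$
By the localization theorem [EdG2], the classes $[P_\nu]$ form a basis of the $T$-equivariant Chow group after tensoring with $\mathbf Q(x_1,\dots,x_n)$. We may therefore write
$$[\Lambda_\mu]=\sum_\nu e_\nu(\mu)\,[P_\nu].$$

Suppose that $\nu$ is a permutation of the regular weight $\mu$. Then $P_\nu$ lies in the smooth open subset $\mathcal H_{\mu,\mathbf F}$ of $\Lambda_\mu$, so $e_\nu(\mu)^{-1}$ is the product of the weights of the normal bundle.

We read these weights from the proof of Lemma 3.1. If $\nu_b>\nu_a$, the weight $x_a-x_b$ occurs $\nu_b-\nu_a$ times in the tangent space of $\mathrm{Gr}_\mu$, and $\nu_b-\nu_a-1$ times among the equations. Let $\beta$ be the product of the nonzero weights of $\mathfrak b$. Then
$$e_\nu(\mu)^{-1}=\beta\prod_{\nu_b>\nu_a}(x_a-x_b). \tag{3.3}$$
In particular $e:=e_\mu(\mu)$ does not depend on $\mu$, and $e_{w\mu}(\mu)=\operatorname{sgn}(w)\,e$.

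**Definition 3.3.** For regular effective $\mu$, put
$$\chi_\mu=\frac{\sum_\nu e^{-1}e_\nu(\mu)\,X^\nu}{\sum_{w\in S_n}\operatorname{sgn}(w)X^{w\eta}}.$$

This is unchanged when $h$ or $s$ is enlarged.

**Proposition 3.4.** *For regular effective $\lambda$, we have $s_{\lambda-\eta}=\sum_\mu a(\lambda,\mu)\chi_\mu$. The $\chi_\mu$ form a basis of $\mathbf Z[X_1,\dots,X_n]^{S_n}$.*

*Proof.* The generic fibre of $\mathbf M(\lambda)$ is the smooth variety $\mathcal H_\lambda[1/p]$. Its fixed components are the $P_{w\lambda}$, and the computation (3.3) applies to them. Its localized class is therefore $e\sum_w\operatorname{sgn}(w)[P_{w\lambda}]$.

Specialization [Ful, §20.3] is linear over the characters of $T$. It takes the class of a subvariety of the generic fibre to the class of the special fibre of its closure. By (3.2),
$$e\sum_w\operatorname{sgn}(w)[P_{w\lambda}]=\sum_\mu a(\lambda,\mu)\sum_\nu e_\nu(\mu)[P_\nu].$$
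Compare the coefficients of $[P_\nu]$ and apply the Weyl character formula. This proves the first assertion. The second follows because the integer matrix $a(\lambda,\mu)$ is unitriangular. $\square$

### 3.3. A presentation of the stack of Wach modules

Now let $f$ be arbitrary. From here on, $\mathcal G,\mathfrak b,\mathcal B,\mathcal H,\mathbf M(\lambda)$ and $\Lambda_\mu$ denote products of $f$ factors, and $L=(\mathcal O_K\otimes A)[v]^n$. Equation (3.2) then holds with $a(\lambda,\mu)=\prod_ja(\lambda_j,\mu_j)$.

Let $(g,M)\in\mathcal H(A)$. The operator $\gamma_g$ acts on $M/v^sM$, since $E^{-h}JL\subset v^sM$. As $J$ divides $\varphi(v^s)$, we may base change $M/v^sM$ along $\varphi$ to $(\mathcal O_K\otimes A)[v]/J$. Denote the result by $\varphi^*M/J$. It carries the semilinear operator $\varphi^*\gamma_g$, which is trivial modulo $vE$ by (2.1).

Let $\mathcal Q\to\mathcal H$ be the $\mathcal G$-torsor of isomorphisms $\iota:\varphi^*M/J\to L/JL$. Let $u\in\mathcal G$ act on $\mathcal Q$ by change of basis, so that $\iota$ is sent to $u\,\iota\,\varphi^*(u)^{-1}$. The map
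$$\delta:\mathcal Q\to\mathfrak b,\qquad \delta(g,M,\iota)=\iota\,(\varphi^*\gamma_g)\,\iota^{-1}\gamma_g^{-1}-1$$
is equivariant for the conjugation action on $\mathfrak b$. Put $Y=\delta^{-1}(0)$, a scheme of finite type over $\mathcal O$.

**Proposition 3.5.** *On $\mathcal O$-algebras in which $p$ is nilpotent, $[Y/\mathcal G]$ is the stack of Wach modules of height $\le h$.*

*Proof.* Here $(\mathcal O_K\otimes A)[v]/J=S_A/J$, and we may replace $L$ by $S_A^n$. Locally on $A$, choose a basis of the image of $\varphi^*M$. A Wach module then becomes a triple $(\tilde g,M,\tilde\iota)$ as above, with no truncation and with $\delta=0$, taken up to $\mathrm{GL}_n(S_A)$. We must show that each point of $Y(A)$ lifts to such a triple, and that $U=1+J\operatorname{End}(L)$ permutes the lifts simply transitively.

Fix a lift $\tilde\iota$ of $\iota$. Put $\Phi(y)=\tilde\iota\,\varphi^*(y)\,\tilde\iota^{-1}$ and $\mathfrak m=(p,v)$. We have $J\operatorname{End}(L)\subset v^s\operatorname{End}(M)$. Since $p\ge3$, we also have $\varphi(v^s)\in EJS$. Hence
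$$\Phi\big(\mathfrak m^iJ\operatorname{End}(L)\big)\subset\mathfrak m^{i+1}J\operatorname{End}(L)\qquad(i\ge0). \tag{3.4}$$

The group $U$ fixes $M$ and $g$, and $u\in U$ sends $\tilde\iota$ to $u\,\Phi(u)^{-1}\tilde\iota$. By (3.4), the map $u\mapsto u\,\Phi(u)^{-1}$ is a bijection of $U$. So $U$ acts simply transitively on the lifts of $\iota$.

Because $\delta=0$, the map $\tilde\gamma\mapsto\tilde\iota\,(\varphi^*\tilde\gamma)\,\tilde\iota^{-1}$ preserves the set of lifts $\tilde\gamma$ of $\gamma_g$. It is a contraction by (3.4). Its unique fixed point is the required lift of $g$. $\square$

For a closed $\mathcal G$-stable subscheme $V\subset\mathcal H$, let $\mathcal Q_V$ and $Y_V$ be its preimages in $\mathcal Q$ and $Y$. When $V=\mathbf M(\lambda)$, we write $\mathcal Q^\lambda$ and $Y^\lambda$.

### 3.4. The generic fibre

Fix $\bar\rho$ and a regular $\lambda$. By (C) and Grothendieck's existence theorem, $[Y^\lambda/\mathcal G]\times_{\mathcal X}\operatorname{Spf}R$ is the completion of a projective $R$-scheme $\mathcal Y$. By (3.2), the points of its closed fibre are the $\lambda$-admissible lattices of $\bar\rho$.

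**Proposition 3.6.** *The map $\mathcal Y\to\operatorname{Spec}R$ induces an isomorphism $\mathcal Y[1/p]\cong\operatorname{Spec}R^\lambda[1/p]$.*

*Proof.* We argue as in [Kis, §1.6]. Let $B$ be a finite local $\mathcal O[1/p]$-algebra. By projectivity, a $B$-point of $\mathcal Y$ comes from a point over a finite flat $\mathcal O$-subalgebra $B^\circ\subset B$. It gives a Wach module $M$ over $B^\circ$ whose pair lies in $\mathbf M(\lambda)$.

By Theorem 2.2 and Lemma 3.1(2), the representation over $B$ is crystalline of weight $\lambda$, and it determines $M[1/p]$. By (A), the map $\mathcal Y[1/p]\to\operatorname{Spec}R[1/p]$ therefore factors through $\operatorname{Spec}R^\lambda[1/p]$ and is injective on $B$-points. Being proper, it is a closed immersion.

It is surjective on closed points by Theorem 2.2(2). The target is reduced, so the map is an isomorphism. $\square$

**Corollary 3.7.** *Every irreducible component of $Y^\lambda[1/p]$ whose closure meets $Y^\lambda_{\mathbf F}$ is generically reduced of dimension $\dim\mathcal G+N$.*

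*Proof.* Let $y$ be a closed point of $Y^\lambda_{\mathbf F}$, and let $y'$ be the corresponding point of the scheme $\mathcal Y$ attached to its representation. The completed local rings at $y$ and $y'$ classify deformations of the same Wach module with two different framings. They become isomorphic after adjoining $n^2$ and $\dim\mathcal G$ variables respectively.

By Proposition 3.6, (A) and excellence, $\widehat{\mathcal O}_{Y^\lambda,y}[1/p]$ is either zero or regular of pure dimension $\dim\mathcal G+N$. $\square$

## 4. Main results

### 4.1. The cycle formula

Let $0^!$ be the equivariant refined Gysin map [Ful, §6.2] for the regular embedding $\{0\}\subset\mathfrak b$, pulled back along $\delta$. It lowers dimension by $\dim\mathcal B$. For regular $\mu$, the class $0^![\mathcal Q_{\Lambda_\mu}]$ therefore has dimension $N$ on the stack $[Y_{\Lambda_\mu}/\mathcal G]$.

**Definition 4.1.** Put $W_\mu=\mathrm{pr}_*\,0^![\mathcal Q_{\Lambda_\mu}]$.

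The pushforward is computed on smooth charts of $\mathcal X_{\rm red}$, where $\mathrm{pr}$ becomes a projective morphism of schemes. Since $\dim\mathcal X_{\rm red}=N$, the result is a cycle and not merely a rational equivalence class. The construction uses only the ring $\mathbf F[[v]]$, the automorphism $\gamma$ and Frobenius.

*Proof of Theorem 1.1.* The assertions about $\chi_\mu$ and $a(\lambda,\mu)$ follow from (3.2) and Proposition 3.4.

Let $Y^{\rm fl}$ be the scheme-theoretic closure of $Y^\lambda[1/p]$. We claim that
$$0^![\mathcal Q^\lambda_{\mathbf F}]=[Y^{\rm fl}_{\mathbf F}] \tag{4.1}$$
in the $\mathcal G$-equivariant Chow group of $Y^\lambda_{\mathbf F}$.

The components of $Y^\lambda[1/p]$ whose closures miss the special fibre form a closed $\mathcal G$-stable subset of $\mathcal Q^\lambda$. Removing it changes neither side of (4.1). By Corollary 3.7, the remaining zero scheme has the expected codimension $\dim\mathcal B$ in $\mathcal Q^\lambda[1/p]$, which is smooth by Lemma 3.1. Hence
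$$0^!\big[\mathcal Q^\lambda[1/p]\big]=\big[Y^\lambda[1/p]\big].$$
Specialization commutes with $0^!$ [Ful, §20.3]. Since $\mathcal Q^\lambda$ and $Y^{\rm fl}$ are flat over $\mathcal O$, specializing gives (4.1).

Next we show that $\mathrm{pr}_*[Y^{\rm fl}_{\mathbf F}]=Z^\lambda$. By (B), this can be checked after pullback to each versal ring $R$. There $Y^{\rm fl}$ corresponds to the closure $\mathcal Y^{\rm fl}$ of $\mathcal Y[1/p]$. By Proposition 3.6, the map $\mathcal Y^{\rm fl}\to\operatorname{Spec}R^\lambda$ is proper and birational. It therefore pushes the divisor of $p$ forward to the divisor of $p$, which is $[\operatorname{Spec}R^\lambda/p]$.

Finally, $\mathcal Q\to\mathcal H$ is smooth, so (3.2) gives $[\mathcal Q^\lambda_{\mathbf F}]=\sum_\mu a(\lambda,\mu)[\mathcal Q_{\Lambda_\mu}]$. Applying $\mathrm{pr}_*$ to (4.1), we obtain $Z^\lambda=\sum_\mu a(\lambda,\mu)W_\mu$.

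The multiplicity of $Z^\lambda$ at $\bar\rho$ is the Hilbert–Samuel multiplicity of $R^\lambda/p$. It is nonzero exactly when $R^\lambda\ne0$. $\square$

By unitriangularity, the theorem also shows that $W_\mu$ is independent of $h$ and $s$.

**Example 4.2.** By Lemma 3.2, $a(\lambda,\mu)\ne0$ forces $\mu_j$ and $\lambda_j$ to agree modulo $p$ as multisets. Suppose that $\lambda_{j,1}-\lambda_{j,n}<p$ for all $j$. Then this congruence, together with $\mu\le\lambda$, gives $\mu=\lambda$. So $Z^\lambda=W_\lambda$ in the Fontaine–Laffaille range.

### 4.2. The lifting criterion

*Proof of Theorem 1.3.* A crystalline lift of weight $\lambda$ gives a point of $\mathcal Y$ by Proposition 3.6. Its reduction is a $\lambda$-admissible lattice.

Conversely, let $M$ be an isolated $\lambda$-admissible lattice, and let $y$ be a closed point of $Y^\lambda_{\mathbf F}$ above it. Then $\mathrm{pr}$, restricted to $[Y^\lambda_{\mathbf F}/\mathcal G]$, is quasi-finite near $M$. By (B),
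$$\dim\mathcal O_{Y^\lambda,y}/p\le\dim\mathcal G+N .$$
On the other hand, $\mathcal O_{\mathcal Q^\lambda,y}$ has dimension $\dim\mathcal B+\dim\mathcal G+N+1$, and $Y^\lambda$ is cut out by $\dim\mathcal B$ equations. Thus
$$\dim\mathcal O_{Y^\lambda,y}\ge\dim\mathcal G+N+1 .$$
So $p$ is not nilpotent in this local ring, and $y$ lifts to a point over the ring of integers of a finite extension of $\mathcal O[1/p]$. By Proposition 3.5, this point is a Wach module lifting $M$. By Theorem 2.2 and Lemma 3.1(2), its representation is crystalline of weight $\lambda$.

It remains to prove that the lattices are isolated in the two cases.

*Case (1).* A sum of two Wach lattices is a Wach lattice. If $M\subset M'$ are Wach lattices, then
$$\deg M-\deg M'=(p-1)\dim_{\mathbf F}M'/M .$$
Hence there is at most one Wach lattice of least degree. The degree of a $\lambda$-admissible lattice is the sum of the entries of $\lambda$, so there is at most one such lattice.

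*Case (2).* We show that the tangent space at each $\lambda$-admissible lattice $M$ is zero. A tangent vector is a Wach lattice $M'=(1+\varepsilon z)M[\varepsilon]$ over the dual numbers, with $z\in\operatorname{End}(M)[1/v]$. Suppose that $z$ has a pole of exact order $m\ge1$.

Then $v^mM'\subset M[\varepsilon]$, and so
$$v^{m+h}\varphi^*M'\subset v^hM[\varepsilon]\subset\varphi^*M[\varepsilon].$$
The least exponent $r$ with $v^r\varphi^*M'\subset\varphi^*M[\varepsilon]$ is $pm$. Therefore $m\le h/(p-1)$.

Since $\gamma$ is trivial on $M'/vM'$, we have $\gamma z\gamma^{-1}-z\in v\operatorname{End}(M)$. Let $z_0\ne0$ be the reduction of $v^mz$ modulo $v$. By (2.1), the coefficient of $v^{1-m}$ in $\gamma z\gamma^{-1}-z$ is
$$c(0)\big([\Theta,z_0]-mz_0\big),$$
and it must vanish. So $m$ is a difference of two eigenvalues of $\Theta$ on one factor of $M/vM$. By Lemma 3.2, this contradicts the hypothesis. $\square$

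### 4.3. Serre weights

For a dominant weight $\nu$, let $V_\nu$ be the Weyl module over $\mathbf F$, viewed as a representation of $\mathrm{GL}_n(\mathbf F_{p^f})$. The crystalline part of the geometric Breuil–Mézard conjecture [EG1, §8.2] asks for cycles $Z_\sigma$, indexed by Serre weights, such that
$$Z^{\nu+\eta}=\sum_\sigma[V_\nu:\sigma]\,Z_\sigma\qquad\text{for all }\nu. \tag{4.2}$$
The weights of $\bar\rho$ should then be those $\sigma$ for which $\bar\rho$ lies on $Z_\sigma$ [GHS].

**Corollary 4.3.** *Let $\sigma$ be the restriction of the simple algebraic module $L(\nu)$, where $\nu$ is $p$-restricted and effective. Expand $\operatorname{ch}L(\nu_j)=\sum_{\mu_j}m(\nu_j,\mu_j)\chi_{\mu_j}$. If cycles satisfying (4.2) exist, then*
$$Z_\sigma=\sum_\mu\Big(\prod_jm(\nu_j,\mu_j)\Big)W_\mu .$$

*Proof.* Consider two additive maps from characters of polynomial representations of $\mathrm{GL}_n^f$ to cycles. The first sends $V$ to $\sum_\sigma[V:\sigma]Z_\sigma$. The second sends $\bigotimes_j\chi_{\mu_j}$ to $W_\mu$. By (4.2) and Theorem 1.1, they agree on Weyl modules, whose characters form a basis. So they agree on $L(\nu)$. $\square$
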